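# Long-range order in the quantum 120-degree model for every spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quantum 120-degree model on $\mathbb Z^3$ has long-range order at all sufficiently low temperatures, including zero, for every spin $\mathcal S$. This includes $\mathcal S=1/2$, the model of $e_g$ orbitals. Earlier proofs needed classical spins or $\mathcal S\gg\beta^2$. The main tool is a general infrared bound for reflection positive quantum spin systems. It applies to any observable that is generated by the operators coupling adjacent lattice planes together with their time derivatives. In dimensions $d\ge3$, ground-state order of such an observable, even if only within planes, implies true long-range order at positive temperature. As a second application we prove Néel order for the large-spin $J_1$–$J_2$ antiferromagnet on $\mathbb Z^3$ at the degenerate point $J_2=J_1/4$.

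## 1. Introduction

When a magnet has more classical ground states than its symmetries account for, fluctuations are expected to select a few of them, so that the system orders after all. The usual justification of this "order by disorder" [17] is a spin-wave calculation, that is, an expansion in the temperature or in the inverse spin. Rigorous work has followed the same route. Biskup, Chayes and Nussinov [1] combined spin-wave and chessboard estimates to prove long-range order in the classical 120-degree model. Biskup, Chayes and Starr [2] transferred this and other chessboard arguments to quantum spins of magnitude $\mathcal S$. With the Hamiltonian normalized by $\mathcal S^{-2}$, their result covers the window $\beta_0\le\beta\le c\sqrt{\mathcal S}$. See [3] for a further application.

These results do not reach the case for which the model was introduced. In transition-metal compounds the "spin" labels two $e_g$ orbitals, so $\mathcal S=1/2$ and the semiclassical expansion has no small parameter [13]. There is numerical evidence for order in this case [16] but, to our knowledge, no proof.

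Infrared bounds [9, 7] do work at small spin; see [11], the survey [4] and the recent computer-assisted advance [6]. You, Tian and Lin [18] used them to prove ground-state order in a two-dimensional relative of the 120-degree model. The standard infrared bound, however, sees only the quadratic form in the Hamiltonian, and so it inherits the classical degeneracy. For the 120-degree model it blows up along three lines in momentum space. At zero temperature it therefore cannot distinguish true order from independently ordered planes. At positive temperature it is not even integrable.

In this paper we remove that obstruction by proving the following principle: *in a reflection positive quantum system, an observable obeys an infrared bound as soon as it can be built from the operators that couple adjacent planes and from their commutators with the Hamiltonian.* The hypothesis is a finite algebraic identity. It involves no small parameter, and non-commutativity is what makes it easy to satisfy.

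The idea is as follows. Expanding in the coupling across a reflection plane writes the partition function as the squared norm of a vector in a Fock space. Inserting a coupling operator at some imaginary time acts on this vector as an annihilation operator. A polynomial in such insertions thus acts as a polynomial $P$ in annihilation operators. The mean square of its jump across the plane is at most the expectation of $[P,P^*]$, which is a sum of local terms. Reflection positivity turns this into a bound of order $|k|^{-2}$. The constant is poor, but we need it only near the singular lines. Elsewhere we use the standard bound.

We apply the principle to two models on $\mathbb Z^3$.

(1) The 120-degree model,
$$H=-\sum_{r}\sum_{\alpha=1}^3T^\alpha_rT^\alpha_{r+\hat e_\alpha},\qquad T_r^\alpha=v_\alpha\cdot\mathbf S_r .\tag{1.1}$$
Here $v_1,v_2,v_3$ are unit vectors in the $xz$-plane of spin space, at mutual angles of $120^\circ$. The version with the opposite sign is obtained by rotating the spins of one sublattice by $\pi$ about the $y$-axis.

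(2) The $J_1$–$J_2$ Heisenberg antiferromagnet at $J_2=J_1/4$. Up to a constant, its Hamiltonian is a sum over elementary squares $Q$,
$$H=\frac18\sum_Q\Big(\sum_{r\in Q}\mathbf S_r\Big)^2.\tag{1.2}$$

In both models a classical ground state can be altered on any single lattice plane at no cost. Our main application, Theorem 5.1, is that model (1) has long-range order and at least six KMS states at all low temperatures, for every $\mathcal S\ge1/2$. Model (2), which has a continuous symmetry, is treated for large $\mathcal S$. Unlike [1, 2], we do not identify the direction of the order in model (1). The method also does not apply to the orbital-compass model.

Sect. 2 collects standard material. The general theorems are stated in Sect. 3 and proved in Sect. 4. The two models are treated in Sect. 5. The Appendix bounds, by hand, the one integral that is needed.

## 2. Preliminaries

This section fixes notation and recalls known facts about reflection positivity.

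### 2.1. Reflection positivity

Let $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$, where $L$ is always even and large. Each site carries a copy of a finite-dimensional space with a fixed basis, and "real" refers to the product basis. For spins, $S^x$, $S^z$ and $iS^y$ are real. The Hamiltonian $H$ comes from a translation-invariant, finite-range interaction with real symmetric terms. We write $\langle-\rangle$ for the Gibbs state on $\mathbb T_L$ at inverse temperature $\beta$, $Z$ for the partition function, and $A_r$ for the translate of $A$ by $r$. Constants $C$ never depend on $L$ or $\beta$.

Fix a direction $\alpha$. Let $\mathfrak A_+$ be the algebra of operators on the half $\{0\le r_\alpha<L/2\}$. Let $\theta$ be the reflection $r_\alpha\mapsto-1-r_\alpha$ followed by complex conjugation.

**Definition 2.1.** The interaction is *reflection positive* if, for each $\alpha$, there is a finite family $\mathcal A^\alpha$ of real local operators, each symmetric or antisymmetric and supported in the plane $r_\alpha=0$, such that
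$$H=H_++\theta H_+-\sum_bA_b\,\theta A_b,\qquad H_+\in\mathfrak A_+ .\tag{2.1}$$
Here $A_b$ runs over all translates of the members of $\mathcal A^\alpha$ into the layers $r_\alpha=0$ and $r_\alpha=L/2-1$.

For model (1) we have $\mathcal A^\alpha=\{T_0^\alpha\}$.

### 2.2. Correlation functions

Write $A(s)=e^{sH}Ae^{-sH}$ and
$$g(A)=\tfrac12\langle A^*A+AA^*\rangle,\qquad\chi(A)=\int_0^\beta\langle A^*(s)A\rangle\,ds,\qquad c(A)=\langle[A^*,[H,A]]\rangle .$$
In an eigenbasis of $H$ with energies $E_i$, put $\omega_{ij}=|E_i-E_j|$ and $w_{ij}=(e^{-\beta E_i}+e^{-\beta E_j})|A_{ij}|^2/2Z$. Then
$$g=\sum w_{ij},\qquad\chi=\sum w_{ij}\frac{2\tanh(\beta\omega_{ij}/2)}{\omega_{ij}},\qquad c=\sum w_{ij}\,2\omega_{ij}\tanh(\beta\omega_{ij}/2).$$
All three are non-negative quadratic forms. For Hermitian $A,A'$ we have $\chi(A+iA')=\chi(A)+\chi(A')$.

**Lemma 2.2.** *For all operators $A,B$ and all $\Omega\ge2/\beta$,*
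$$g(A)\le\beta^{-1}\chi(A)+\tfrac12\sqrt{\chi(A)c(A)},\tag{2.2}$$
$$g(A)\le\Omega^{-1}c(A)+2\Omega\,\chi(B)+2g(A-B).\tag{2.3}$$

*Proof.* The standard bound (2.2) follows from $\frac\omega2\coth\frac{\beta\omega}2\le\frac1\beta+\frac\omega2$ and the Cauchy–Schwarz inequality. For (2.3), the terms of $g(A)$ with $\omega_{ij}>\Omega$ sum to at most $c(A)/\Omega$, because $2\tanh1>1$. In the other terms use $|A_{ij}|^2\le2|B_{ij}|^2+2|A_{ij}-B_{ij}|^2$ and $\frac\omega2\coth\frac{\beta\omega}2\le\Omega$. ∎

Let $\mathbb T_L^\star\subset(-\pi,\pi]^d$ be the reciprocal torus. For a Hermitian observable $O$ put $\hat O(k)=L^{-d/2}\sum_re^{-ik\cdot r}O_r$. The *spectral measure* of $O$ is
$$\mu_{L,\beta}=L^{-d}\sum_{k\in\mathbb T_L^\star}g(\hat O(k))\,\delta_k .$$
Its Fourier coefficients are $\operatorname{Re}\langle O_0O_r\rangle$, and this also defines the spectral measure in a translation-invariant state on $\mathbb Z^d$. The usual measure of long-range order is the atom
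$$\mu_{L,\beta}(\{0\})=\Big\langle\Big(L^{-d}\sum_rO_r\Big)^2\Big\rangle .$$

### 2.3. Gaussian domination

**Lemma 2.3** ([7, 8]). *Let $H=H'+\frac12\sum_jD_j^2$ with real symmetric $D_j$. Assume the following for every reflection $\theta$ in planes between sites:*

- *$H'$ has the form (2.1).*
- *Each $D_j$ either lies in one half, or is "crossing", meaning that it equals $A-\theta A$ with $A\in\mathfrak A_+$ real symmetric.*
- *$\theta$ permutes the $D_j$ up to sign.*

*Assume also that every $D_j$ is crossing for some reflection. Then $\chi(\sum_jh_jD_j)\le\sum_j|h_j|^2$ for all complex $h_j$.*

We recall the argument. For real $h$, let $Z(h)$ be the partition function with $D_j$ replaced by $D_j+h_j$. The Cauchy–Schwarz inequality of [7] gives $Z(h)^2\le Z(h^+)Z(h^-)$. Here $h^\pm$ copies one half of $h$ to the other half and vanishes on the crossing terms. Hence a maximizer of $Z(h)$ with the largest number of zeros vanishes identically. Expanding $Z(h)\le Z(0)$ to second order gives the claim.

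## 3. Main results

Throughout this section the interaction is reflection positive.

### 3.1. An infrared bound for generated observables

Write $\operatorname{ad}_HA=[H,A]$.

**Definition 3.1.** A real symmetric local observable $O$ is *generated in direction $\alpha$* if it is a real non-commutative polynomial in the operators
$$\operatorname{ad}_H^{\,j}A_r,\qquad j\ge0,\quad A\in\mathcal A^\alpha,\quad r_\alpha=0 .$$
It is *generated* if this holds for every $\alpha$.

**Theorem 3.2.** *Let $O$ be generated. For each $\epsilon>0$ there is $C<\infty$ such that, for all $\beta\ge1$, all large $L$ and all $K\subset\mathbb T_L^\star\setminus\{0\}$,*
$$\mu_{L,\beta}(K)\le\epsilon+\frac C{L^d}\sum_{k\in K}\Big(\frac1{|k|}+\frac1{\beta|k|^2}\Big).\tag{3.1}$$

The sum is what a system with positive stiffness in every direction would produce. The Hamiltonian itself need not contain any such stiffness for $O$.

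### 3.2. From zero to positive temperature

**Corollary 3.3.** *Let $d\ge3$ and let $O$ be generated. Suppose that $L_n\to\infty$, $\beta_n\ge1$ and $\mu_{L_n,\beta_n}\to\mu$ weakly. Then $\mu$ is absolutely continuous off the origin, and*
$$\mu_{L_n,\beta_n}(\{0\})\to\mu(\{0\}).$$

**Corollary 3.4.** *Let $d\ge3$ and let $O$ be generated. Suppose that, in every translation-invariant state of minimal energy density, the singular part of the spectral measure of $O$ has mass at least $m^2$. Then*
$$\liminf_{L,\beta\to\infty}\Big\langle\Big(L^{-d}\sum_rO_r\Big)^2\Big\rangle\ge m^2 .$$

The limit here is joint. In particular, if $m>0$ there is long-range order at every fixed, sufficiently low temperature.

*Remarks 3.5.*

(1) Order within lattice planes produces spectral mass on a line, which is singular. So Corollary 3.4 upgrades planar order at zero temperature to full order at positive temperature.

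(2) The hypothesis on $O$ cannot be dropped, as a stack of uncoupled Ising planes shows.

(3) A symmetry that commutes with $H$ and with the operators $A_r$ of Definition 3.1 also commutes with everything they generate. In the orbital-compass model, rotating one lattice line by $\pi$ is such a symmetry. This is why the spins of that model are not generated.

## 4. Proofs

### 4.1. Time-ordered functionals and Fock space

Fix a direction $\alpha$. We use commuting formal symbols $A[s]$, where $A$ is an operator and $s\in\mathbb R$. A *functional* is a finite sum of expressions
$$\int\phi(s_1,\dots,s_m)\,A_1[s_1]\cdots A_m[s_m]\,ds\tag{4.1}$$
with $\phi$ bounded and compactly supported.

The time-ordering $\mathcal T$ turns a functional into an operator. It replaces each $A_i[s_i]$ by $A_i(s_i)$ and arranges the factors with times decreasing from left to right. We put $\langle\!\langle F\rangle\!\rangle=\langle\mathcal TF\rangle$. If all times lie in $[0,\beta]$, Hölder's inequality for traces gives
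$$\big|\langle\!\langle A_1[s_1]\cdots A_m[s_m]\rangle\!\rangle\big|\le\prod_i\|A_i\|.\tag{4.2}$$
The reflection acts antilinearly on functionals by $\theta(A[s])=(\theta A)[s]$.

Let $z=(b,s)$ range over the pairs of an index from (2.1) and a time in $[0,\beta]$, and write $A[z]=A_b[s]$. Consider the bosonic Fock space of sequences of symmetric functions $\Phi^{(n)}(z_1,\dots,z_n)$, with
$$(\Phi,\Psi)=\sum_{n\ge0}\frac1{n!}\int\overline{\Phi^{(n)}}\,\Psi^{(n)}.$$
The operators $(a(z)\Phi)^{(n)}=\Phi^{(n+1)}(z,\,\cdot\,)$ and their adjoints obey the canonical commutation relations.

Call $F$ a *functional on the positive half* if its operators lie in $\mathfrak A_+$ and its times lie in $[0,\beta]$. For such $F$ define
$$\Psi_F^{(n)}(z_1,\dots,z_n)=Z^{-1/2}\operatorname{Tr}_+\Big(e^{-\beta H_+}\,\mathcal T_+\big(A[z_1]\cdots A[z_n]F\big)\Big).$$
The trace is over the positive half, and $\mathcal T_+$ is defined with $H_+$ in place of $H$. At fixed $L$ and $\beta$, the supremum of $|\Psi_F^{(n)}|$ grows at most exponentially in $n$. So $\Psi_F$ lies in the domain of every power of the number operator, which justifies the manipulations below.

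The next lemma is the usual proof of reflection positivity [7, 8], with the Hilbert space kept explicit.

**Lemma 4.1.** *For functionals $F,G$ on the positive half,*
$$\langle\!\langle F\,\theta G\rangle\!\rangle=(\Psi_G,\Psi_F),\qquad a(z)\Psi_F=\Psi_{A[z]F}.$$
*In particular $\langle\!\langle F\,\theta F\rangle\!\rangle\ge0$, and $\Psi:=\Psi_1$ is a unit vector.*

*Proof.* Expand every exponential of $H$ in its Dyson series about $H_++\theta H_+$. The $n$-th order inserts $\frac1{n!}\int\prod_iA[z_i]\,\theta A[z_i]$ into the time-ordered product. Operators on different halves commute, and $\operatorname{Tr}(X\,\theta Y)=\operatorname{Tr}_+X\;\overline{\operatorname{Tr}_+Y}$ for $X,Y\in\mathfrak A_+$. This proves the first identity. The second is immediate from the definitions. ∎

We also need locality of the evolution over short imaginary times.

**Lemma 4.2.** *There is $\tau_0\in(0,1/8]$, depending only on the interaction, with the following property. For all local $A,A'$ there is $C$ such that, whenever $|s|,|s'|\le3\tau_0$,*
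$$\|A(s)-A\|\le C|s|,\qquad\sum_r\|[A(s),A'_r(s')]\|\le C .$$

*Proof.* The operator $\operatorname{ad}_H^nA$ is supported within distance $O(n)$ of the support of $A$. Its norm is at most $C_A\gamma^nn!$, where $\gamma$ depends only on the interaction [5, Theorem 6.2.4 and its proof]. Take $3\tau_0\gamma\le1/2$ and expand $A(s)$ and $A'_r(s')$ in power series. The terms of orders $n$ and $n'$ commute for all but $O((1+n+n')^d)$ values of $r$. ∎

### 4.2. The susceptibility of a composite

A *composite* in direction $\alpha$ is a functional $\mathcal B$, independent of $L$ and $\beta$, with two properties:

- Its operators are of the form $A_r$ with $A\in\mathcal A^\alpha$ and $r_\alpha=0$.
- Its kernels are real and supported in $[-\tau,\tau]^m$ for some $\tau\le\tau_0$.

We write $\mathcal B_r[s]$ for its translate by $r$ in space and $s$ in time. The principal estimate is the following.

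**Proposition 4.3.** *Let $\mathcal B$ be a composite in direction $\alpha$ such that $B=\mathcal T\mathcal B$ is Hermitian. Then, for all $\beta\ge1$, all large $L$ and all $k\in\mathbb T_L^\star$ with $k_\alpha\ne0$,*
$$\chi(\hat B(k))\le\frac C{1-\cos k_\alpha}.$$

*Proof.* For $f\colon\mathbb T_L\to\mathbb R$ let
$$\mathcal I(f)=\sum_rf(r)\int_\tau^{\beta-\tau}\mathcal B_r[s]\,ds,\qquad\Gamma(f,f')=\langle\!\langle\mathcal I(f)\,\mathcal I(f')\rangle\!\rangle .$$
Define $X(f,f')$ in the same way, with $\mathcal B_r[s]$ replaced by the single symbol $B_r[s]$. Both are real, symmetric, translation-invariant bilinear forms. Reflection positivity applies to $\Gamma$, while $X$ controls the susceptibility.

*Step 1: comparison of $\Gamma$ and $X$.* Put $B_f=\sum_rf(r)B_r$. The function $u\mapsto\langle B_f(u)B_f\rangle$ is non-negative on $[0,\beta]$ and symmetric about $\beta/2$. Since $\ell:=\beta-2\tau\ge3\beta/4$,
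$$X(f,f)=2\int_0^\ell(\ell-u)\langle B_f(u)B_f\rangle\,du\ge\frac\beta4\,\chi(B_f).\tag{4.3}$$

Next compare $\mathcal T(\mathcal B_r[s]\mathcal B_{r'}[s'])$ with $B_r(s)B_{r'}(s')$ for $s\ge s'$. They are equal when $s-s'>2\tau$. Otherwise shift both times by $-s'$, which does not change expectations. All times then lie in $[-3\tau,3\tau]$. The two products differ by a bounded number of transpositions of a factor of $\mathcal B_r$ with a factor of $\mathcal B_{r'}$. By Lemma 4.2, the norm of their difference, summed over $r'$, is bounded. The pairs $(s,s')$ in question have measure at most $4\tau\beta$, so
$$|\Gamma(f,f)-X(f,f)|\le C\beta\|f\|_2^2.\tag{4.4}$$

*Step 2: the jump across one plane.* Fix a real function $f$ on a layer perpendicular to $\hat e_\alpha$, and let $f_n$ be its copy on the layer $r_\alpha=n$. The kernels and the coupling operators are real, so
$$\theta\,\mathcal I(f_n)=\mathcal I(f_{-1-n}).\tag{4.5}$$
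For $m\in\mathbb Z/L\mathbb Z$ define $G(m)=\Gamma(f_0-f_1,\,f_m-f_{m+1})$. This is an even function of $m$. We claim that
$$G(0)\le C\beta\|f\|_2^2.\tag{4.6}$$

Let $F=\mathcal I(f_0)$, so that $G(0)=\langle\!\langle(F-\theta F)^2\rangle\!\rangle$. The functional $F$ is a polynomial in the symbols $A[z]$. Let $P$ be the same polynomial in the operators $a(z)$. By Lemma 4.1, $\Psi_F=P\Psi$ and $\Psi_{F^2}=P^2\Psi$. Therefore
$$\begin{aligned}G(0)&=\big(\Psi,(P^2+P^{*2}-2P^*P)\Psi\big)\\&=-\|(P-P^*)\Psi\|^2+(\Psi,[P,P^*]\Psi)\;\le\;(\Psi,[P,P^*]\Psi).\end{aligned}$$

Write $P=\sum_rf(r)\int P_{r,s}\,ds$, where $P_{r,s}$ corresponds to $\mathcal B_r[s]$. By Wick's theorem, $[P_{r,s},P^*_{r',s'}]$ is a finite sum of normal-ordered terms, each with at least one contraction. It therefore vanishes unless $|r-r'|\le C$ and $|s-s'|\le2\tau$.

The kernels of these terms are bounded, with supports of bounded measure. By Lemma 4.1, a normal-ordered monomial has expectation
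$$\Big(\Psi,\prod_ia^*(z_i)\prod_ja(z'_j)\Psi\Big)=\Big\langle\!\Big\langle\prod_jA[z'_j]\prod_i\theta A[z_i]\Big\rangle\!\Big\rangle,$$
which is bounded by (4.2). Summing over $r,r'$ and integrating over $s,s'$ gives (4.6).

*Step 3: from one plane to all wave numbers.* For $0\le j\le L/2-2$, the functional $\mathcal I(f_j-f_{j+1})$ lives on the positive half. By (4.5) its reflection is $-\mathcal I(f_{-2-j}-f_{-1-j})$. Lemma 4.1 then gives $G(2j+2)\le0$. Thus $G(m)\le0$ for every even $m\ne0$.

For $p\in\frac{2\pi}L\mathbb Z$ put $\hat G(p)=\sum_mG(m)\cos pm$. Then
$$\hat G(p)+\hat G(p+\pi)+\hat G(0)+\hat G(\pi)=2\sum_{m\text{ even}}G(m)(1+\cos pm)\le4G(0).\tag{4.7}$$

Define $\hat G_X$ in the same way from $X$. By (4.4), $|\hat G-\hat G_X|\le C\beta\|f\|_2^2$. With $\varphi=\sum_ne^{ipn}f_n$, translation invariance and (4.3) give
$$\hat G_X(p)=\frac{2(1-\cos p)}L\,X(\bar\varphi,\varphi)\ge\frac{\beta(1-\cos p)}{2L}\,\chi(B_\varphi)\ge0 .$$
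So after $\hat G$ is replaced by $\hat G_X$, all four terms on the left of (4.7) are non-negative, and by (4.6) each is at most $C\beta\|f\|_2^2$. We conclude that
$$(1-\cos p)\,\chi(B_\varphi)\le C\|\varphi\|_2^2 .$$
Finally take $p=-k_\alpha$, and let $f$ be the real and then the imaginary part of the transverse plane wave. The triangle inequality for $\chi^{1/2}$ completes the proof. ∎

Step 3 is a lattice version of the Källén–Lehmann argument that motivated [9]; compare [15]. The point of Step 2 is that it supplies the input to that argument for observables that are absent from the Hamiltonian.

### 4.3. Proofs of the main results

*Proof of Theorem 3.2.* We first approximate $O$ by composites. Fix $\alpha$ and consider a monomial $\prod_{i=1}^m\operatorname{ad}_H^{\,j_i}A_i$ in the representation of $O$. Choose smooth probability densities $u_1,\dots,u_m$ supported in disjoint subintervals of $[-\tau,\tau]$, in decreasing order of time. Use the kernel $\prod_i(-1)^{j_i}u_i^{(j_i)}(s_i)$ in (4.1). Since $\frac d{ds}A(s)=(\operatorname{ad}_HA)(s)$, the time-ordered operator is
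$$\prod_{i=1}^m\int u_i(s)\,(\operatorname{ad}_H^{\,j_i}A_i)(s)\,ds .$$
By Lemma 4.2 it converges in norm to the monomial as $\tau\to0$, uniformly in $L$.

The coupling operators satisfy $A(s)^*=\pm A(-s)$. So the adjoint of a time-ordered composite is again a time-ordered composite, and we may pass to Hermitian parts. Hence for each $\alpha$ there is a composite in direction $\alpha$ whose operator $B^\alpha$ is Hermitian and obeys $\|B^\alpha-O\|^2\le\epsilon/2d$.

Given $k\ne0$, choose $\alpha$ with $|k_\alpha|$ maximal. Proposition 4.3 gives $\chi(\hat B^\alpha(k))\le C|k|^{-2}$. Locality gives $c(\hat O(k))\le C$. Inequality (2.3) with $\Omega=|k|+2/\beta$ now yields
$$g(\hat O(k))\le C\Big(\frac1{|k|}+\frac1{\beta|k|^2}\Big)+2\sum_{\alpha=1}^dg\big(\hat O(k)-\hat B^\alpha(k)\big).$$
Sum over $k\in K$. By Parseval's identity,
$$L^{-d}\sum_kg\big(\hat O(k)-\hat B^\alpha(k)\big)=g(O-B^\alpha)\le\frac\epsilon{2d}.$$
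This proves (3.1). ∎

*Proof of Corollary 3.3.* Let $\mu_n'$ be $\mu_{L_n,\beta_n}$ with its atom at the origin removed, and let $\mu'$ be any subsequential limit of these measures. Let $0\le F\le1$ be continuous, and apply (3.1) to the level sets of $F$. Since $d\ge3$, the Riemann sums of $F(k)|k|^{-2}$ converge. We obtain
$$\int F\,d\mu'\le\epsilon+C\int F(k)|k|^{-2}\,dk .$$
Let $F$ decrease to the indicator of a compact Lebesgue-null set, and then let $\epsilon\to0$. This shows that $\mu'$ is absolutely continuous. As $\mu-\mu'$ is a multiple of $\delta_0$, both claims follow. ∎

*Proof of Corollary 3.4.* Take $L_n,\beta_n\to\infty$ realizing the lower limit, and pass to a subsequence along which the Gibbs states converge locally. The entropy per site is bounded, so the limit state minimizes the energy density. Its spectral measure $\mu$ is the weak limit of $\mu_{L_n,\beta_n}$. By Corollary 3.3, the singular part of $\mu$ is its atom at the origin, whose mass is $\lim_n\mu_{L_n,\beta_n}(\{0\})$. ∎

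## 5. Applications

The strategy is the same for both models. Let $\mathcal L$ be the union of the three coordinate axes in momentum space. Away from $\mathcal L$ we use Gaussian domination. A sum rule then shows that, as $L,\beta\to\infty$, some spectral mass must lie on $\mathcal L$. This part follows the ground-state method of Neves and Perez [12] and of Kennedy, Lieb and Shastry [11]. Corollary 3.3 then places that mass at the origin.

### 5.1. The 120-degree model

Put $m_{1/2}^2=1/400$, and $m_{\mathcal S}^2=\mathcal S(\mathcal S-\frac23)$ for $\mathcal S\ge1$.

**Theorem 5.1 (120-degree model).** *Consider the Hamiltonian (1.1) with any spin $\mathcal S\in\{\frac12,1,\frac32,\dots\}$. There are $\beta_0,L_0<\infty$ such that, for all $\beta\in[\beta_0,\infty]$ and all even $L\ge L_0$,*
$$\Big\langle\Big(\frac1{L^3}\sum_rS^x_r\Big)^2+\Big(\frac1{L^3}\sum_rS^z_r\Big)^2\Big\rangle\ge m_{\mathcal S}^2 .\tag{5.1}$$
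*For each finite $\beta\ge\beta_0$ there are at least six distinct translation-invariant KMS states. Their magnetizations in the $xz$-plane have length at least $m_{\mathcal S}$ and are related by rotations through $60^\circ$.*

At high temperature the KMS state is unique, so the model has a phase transition.

We begin with the algebraic hypothesis.

**Lemma 5.2.** *The observables $S_0^x$ and $S_0^z$ are generated.*

*Proof.* By symmetry it suffices to treat $\alpha=3$. Write $T=T^3$, and let $N$ be the perpendicular spin component in the $xz$-plane, with the sign chosen so that $T^{1,2}=-\frac12T\pm\frac{\sqrt3}2N$. Let $V$ consist of the origin and its four neighbors $\pm\hat e_1,\pm\hat e_2$. Then
$$[H,T_0]=\frac{\sqrt3}4[N_0,T_0]\Big(T_{\hat e_1}+T_{-\hat e_1}-T_{\hat e_2}-T_{-\hat e_2}-\sqrt3\sum_{r\in V\setminus\{0\}}N_r\Big).$$
We show that this operator and the $T_r$, $r\in V$, generate all real matrices on $V$.

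Use a real joint eigenbasis $|M\rangle$ of the $T_r$, where $M\in\{-\mathcal S,\dots,\mathcal S\}^V$. Every projection $|M\rangle\langle M|$ is a real polynomial in the $T_r$. So the algebra contains $|M\rangle\langle M'|$ whenever $\langle M|[H,T_0]|M'\rangle\ne0$. On one site, $N$ and $[N,T]$ have non-zero entries exactly between consecutive eigenvalues of $T$. The following moves therefore have non-zero matrix elements:

(a) change $M_0$ and one other $M_r$ by $\pm1$ each, with any signs;

(b) change only $M_0$ by $\pm1$, provided $M_{\hat e_1}+M_{-\hat e_1}\ne M_{\hat e_2}+M_{-\hat e_2}$.

The value $M_0$ can always move in at least one direction, so moves (a) can bring the four outer values to $-\mathcal S$. Raising one outer value and lowering it again can change $M_0$ by $\pm2$. Hence moves (a) connect all configurations with the same parity of $\sum_r(M_r+\mathcal S)$. One move (b) joins the two parity classes. So the algebra contains all matrix units. ∎

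Next we turn to Gaussian domination. We have $\sum_\alpha v_\alpha v_\alpha^{\mathsf T}=\frac32\mathbb 1$ on the $xz$-plane. So the $2\times2$ matrix
$$\Lambda(k)=\frac23\sum_\alpha\cos k_\alpha\;v_\alpha v_\alpha^{\mathsf T}$$
has eigenvalues $-1\le\lambda_-\le\lambda_+\le1$, and $\lambda_+=1$ only on $\mathcal L$. For $0\le\kappa\le1$ define
$$I(\kappa)=\frac12\sum_\pm\int_{[-\pi,\pi]^3}\frac{dk}{(2\pi)^3}\,\big(\lambda_\pm+\tfrac12\big)_+\sqrt{\frac{1+\kappa\lambda_\mp}{1-\lambda_\pm}} .$$

**Proposition 5.3.** *For all $\kappa\in[0,1]$ we have $I(\kappa)\le1.403$.*

What matters for $\mathcal S=1/2$ is that $1.403<\sqrt2$. The proof is in the Appendix.

*Proof of Theorem 5.1.* Put
$$e=\langle T^\alpha_0T^\alpha_{\hat e_\alpha}\rangle,\qquad e'=-\langle S^y_0S^y_{\hat e_\alpha}\rangle,\qquad q=\langle(S_0^x)^2+(S_0^z)^2\rangle .$$
The Hamiltonian is invariant under a $120^\circ$ spin rotation combined with a cyclic permutation of the lattice axes. So $e$ and $e'$ do not depend on $\alpha$. Reflection positivity gives $e'\ge0$.

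Let $w_\pm$ be orthonormal real eigenvectors of $\Lambda(k)$. Write $g_\pm,\chi_\pm,c_\pm$ for the forms of Sect. 2.2 evaluated at $w_\pm\cdot\hat{\mathbf S}(k)$.

*Step 1: the bound off $\mathcal L$.* We have
$$H=\frac12\sum_{r,\alpha}(T_r^\alpha-T^\alpha_{r+\hat e_\alpha})^2-\frac32\sum_r\big((S_r^x)^2+(S_r^z)^2\big).$$
Apply Lemma 2.3 with $h_{r,\alpha}=v_\alpha\cdot(u_r-u_{r+\hat e_\alpha})$, where $u_r=L^{-3/2}e^{-ik\cdot r}w_\pm$. Then $\sum hD=3(1-\lambda_\pm)\,w_\pm\cdot\hat{\mathbf S}(k)$ and $\sum|h|^2=3(1-\lambda_\pm)$. Hence
$$\chi_\pm\le\frac1{3(1-\lambda_\pm)} .$$

To compute $c_\pm$, consider a bond $(r,r')$ in direction $\alpha$. Write $T=T^\alpha$, let $N=n_\alpha\cdot\mathbf S$ be the perpendicular component in the $xz$-plane, and let $B=aT+bN$ with real $a,b$. The commutation relations give
$$[B_r,[-T_rT_{r'},B_r]]=b^2T_rT_{r'}-abN_rT_{r'},\qquad[B_{r'},[-T_rT_{r'},B_r]]=-b^2S^y_rS^y_{r'} .$$
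The term $N_rT_{r'}$ has zero expectation. Indeed, $H$ is invariant under rotating all spins by $\pi$ about $v_\alpha$ and exchanging the two other lattice axes. It follows that
$$c_\pm=2\sum_\alpha(w_\pm\cdot n_\alpha)^2(e+e'\cos k_\alpha)=3(e+e'\lambda_\mp),$$
where we used $(w_\pm\cdot n_\alpha)^2=(w_\mp\cdot v_\alpha)^2$. Positivity of $c_\pm$ at $k=(\pi,\pi,\pi)$ shows that $e'\le e$. By (2.2), for $k\notin\mathcal L$,
$$g_\pm(k)\le\frac1{3\beta(1-\lambda_\pm)}+\frac12\sqrt{\frac{e+e'\lambda_\mp}{1-\lambda_\pm}} .\tag{5.2}$$

*Step 2: the sum rule.* Parseval's identity gives
$$L^{-3}\sum_{k,\pm}g_\pm=q,\qquad L^{-3}\sum_{k,\pm}\lambda_\pm g_\pm=2e .$$
In particular $q\ge2e$, and
$$2e+\frac q2=L^{-3}\sum_{k,\pm}\big(\lambda_\pm+\tfrac12\big)g_\pm(k).\tag{5.3}$$

Let $\nu_{L,\beta}$ be the sum of the spectral measures of $S_0^x$ and $S_0^z$. It gives mass $L^{-3}(g_++g_-)$ to $k$, and its atom at the origin is the left-hand side of (5.1).

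Take any sequence $L_n,\beta_n\to\infty$, and pass to a subsequence along which $e,e',q$ and $\nu_{L_n,\beta_n}$ converge. Denote the limits by $e,e',q,\nu$. A spin-polarized product state has energy $-\frac32\mathcal S^2$ per site, so $e\ge\mathcal S^2/2$.

Let $U$ be a closed tubular neighborhood of $\mathcal L$. In (5.3), use $\lambda_\pm+\frac12\le\frac32$ on $U$, and use (5.2) off $U$. Off $U$ the term with $1/\beta$ tends to zero uniformly and the Riemann sums converge. Hence
$$2e+\frac q2\le\frac32\,\nu(U)+\sqrt e\;I(e'/e).$$
Now shrink $U$ to $\mathcal L$. By Lemma 5.2 and Corollary 3.3,
$$\nu(\mathcal L)=\nu(\{0\})=\lim_n\nu_{L_n,\beta_n}(\{0\}).$$
Proposition 5.3 therefore gives
$$\frac32\lim_n\nu_{L_n,\beta_n}(\{0\})\ge2e+\frac q2-1.403\sqrt e .\tag{5.4}$$

*Step 3: conclusion.* If $\mathcal S=1/2$, then $q=1/2$ and $e\ge1/8$. The right-hand side of (5.4) increases with $e$ in this range, so it is at least $\frac12-1.403/\sqrt8>0.0039$. If $\mathcal S\ge1$, it is at least $3e-1.403\sqrt e\ge\frac32\mathcal S^2-0.993\,\mathcal S$.

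In both cases the limit in (5.4) strictly exceeds $m_{\mathcal S}^2$. The sequence was arbitrary, so (5.1) holds for all large $L$ and $\beta$. The case $\beta=\infty$ follows by letting $\beta\to\infty$ at fixed $L$.

Finally fix a finite $\beta\ge\beta_0$, and take a limit of the torus states. It is a translation-invariant KMS state, and its measure $\nu$ has an atom of mass at least $m_{\mathcal S}^2$ at the origin. Its ergodic components are again KMS states [10]. The mass of the atom is the average over these components of the squared magnetization in the $xz$-plane. So some component has magnetization of length at least $m_{\mathcal S}$. A spin rotation by $60^\circ$, combined with a cyclic permutation of the lattice axes, preserves $H$ and produces the other five states. ∎

*Remark 5.4.* The value of $m_{1/2}$ is surely far from optimal, and we have not estimated $\beta_0$. Corollary 3.3 also shows that the torus states have no stratified order at low temperature or in the ground state: the spectral measure of the spins in the $xz$-plane has no singular part away from $k=0$.

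### 5.2. The frustrated Heisenberg antiferromagnet

For model (2), any stack of Néel-ordered planes is a classical ground state, and each plane may have its own Néel vector. Write $(-1)^r$ for the parity of the site $r$.

**Theorem 5.5 ($J_1$–$J_2$ model).** *There is an absolute constant $C_0$ such that, for the Hamiltonian (1.2) with any spin $\mathcal S$,*
$$\liminf_{L,\beta\to\infty}\Big\langle\Big(\frac1{L^3}\sum_r(-1)^r\mathbf S_r\Big)^2\Big\rangle\ge\mathcal S(\mathcal S-C_0).$$
*In particular, for $\mathcal S>C_0$ there is Néel order at all sufficiently low temperatures.*

*Proof.* Rotate the odd sublattice by $\pi$ about the $y$-axis. The Hamiltonian then has the form (2.1), with coupling operators
$$\tfrac12(S^x_r-S^x_{r'}),\qquad\tfrac i2(S^y_r+S^y_{r'}),\qquad\tfrac12(S^z_r-S^z_{r'})$$
for the bonds $(r,r')$ of a layer. If $r\ne r'$ are neighbors of the origin in its layer, then
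$$[S_0^x-S_r^x,\;i(S_0^y+S^y_{r'})]=-S_0^z .$$
So $O=S^z_0$ is generated.

Apply Lemma 2.3 with $D_Q=\frac12\sum_{r\in Q}(-1)^rS_r^z$ and $h_Q=\frac12L^{-3/2}\sum_{r\in Q}(-1)^re^{-ik\cdot r}$. This gives
$$\chi(\hat O(k))\le\frac1{\Delta(k)},\qquad\Delta(k)=\sum_{\alpha<\alpha'}(1-\cos k_\alpha)(1-\cos k_{\alpha'}).$$
The function $\Delta$ vanishes exactly on $\mathcal L$. It is at least a constant times $|k_1k_2k_3|^{4/3}$, so $\Delta^{-1/2}$ is integrable. The double commutator is bilinear in the spins, so $c(\hat O(k))\le C\mathcal S^2$ with $C$ independent of $\mathcal S$.

By rotation invariance the spectral measure has total mass $\mathcal S(\mathcal S+1)/3$. Use (2.2) off a neighborhood of $\mathcal L$, as in Step 2 above. Every limit $\mu$ as $L,\beta\to\infty$ then obeys
$$\mu(\mathcal L)\ge\frac{\mathcal S(\mathcal S+1)}3-C\mathcal S\int\Delta(k)^{-1/2}\,dk .$$
Corollary 3.3 and rotation invariance finish the proof. ∎

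## 6. Appendix

Here we prove Proposition 5.3. Let $\mathbb E$ denote the average over uniform $k$ and over the two orderings $(\lambda,\lambda')$ of the eigenvalues of $\Lambda(k)$. Then
$$I(\kappa)=\mathbb E\big[\phi(\lambda)\sqrt{1+\kappa\lambda'}\,\big],\qquad\phi(\lambda)=\frac{(\lambda+\frac12)_+}{\sqrt{1-\lambda}} .$$
We bound $\phi$ by a quadratic polynomial plus a function supported near $\lambda=1$. Let
$$p(\lambda)=\tfrac{10}{11}\big(\lambda+\tfrac34\big)^2 .$$
Define $\rho(u)=(\phi-p)(1-u)-(\phi-p)(\frac12)$ for $0<u\le\frac12$, and $\rho(u)=0$ for $u>\frac12$.

**Lemma 6.1.** *On $[-1,1)$ we have $\phi(\lambda)\le p(\lambda)+\rho(1-\lambda)$. The function $\rho$ is non-increasing, and $\int_0^{1/2}\rho(u)\,du\le0.8566$.*

*Proof.* For the first claim it suffices to show that $p\ge\phi$ on $[-\frac12,\frac12]$. Put $t=\sqrt{1-\lambda}\in[\sqrt{1/2},\sqrt{3/2}\,]$. We have the exact identity
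$$\begin{aligned}11t\,(p-\phi)&=10t^5-35t^3+11t^2+30.625\,t-16.5\\&=(t-1.08)^2\big(10t^3+21.6\,t^2-0.008\,t-14.21152\big)+\big(0.076316928-0.062552\,t\big).\end{aligned}$$
The cubic factor is increasing on this range and exceeds $0.1$ at $t=\sqrt{1/2}$. The last bracket is positive for $t\le1.2$. For $1.2\le t\le\sqrt{3/2}$, the first term exceeds $0.4$ and the last bracket exceeds $-0.001$. So $p\ge\phi$.

Next, $\phi'(\frac12)=2\sqrt2>\frac{25}{11}=p'(\frac12)$, and on $[\frac12,1)$ we have $\phi''\ge2\sqrt2>p''$. So $\rho$ is non-increasing. Direct integration gives
$$\int_0^{1/2}\rho=\frac{4\sqrt2}3-\frac{10}{11}\cdot\frac{109}{96}+\frac12\Big(\frac{125}{88}-\sqrt2\Big)<0.8566 .\qquad∎$$

**Lemma 6.2.** *Let $\bar w=\sqrt{1+\kappa/3}$. For $0<s\le\frac12$,*
$$W(s):=\mathbb E\big[\mathbf 1_{\{1-\lambda<s\}}\sqrt{1+\kappa\lambda'}\,\big]\le0.6161\,\bar w\,s .$$

*Proof.* By symmetry we may restrict to $0\le k_1\le k_2\le k_3\le\pi$, with density $6/\pi^3$. Put $E_\alpha=1-\cos k_\alpha$, so that $\mathbb 1-\Lambda=\frac23\sum_\alpha E_\alpha v_\alpha v_\alpha^{\mathsf T}$. Lowering $E_3$ to $E_2$ in this matrix gives the first of the following bounds, and testing it against $v_3$ gives the second:
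$$1-\lambda_+\ge\tfrac13(2E_1+E_2),\qquad1-\lambda_-\ge\tfrac23E_3 .\tag{6.1}$$
Write $W=W_++W_-$ according to whether $\lambda=\lambda_+$ or $\lambda=\lambda_-$.

Consider $W_+$ first. By (6.1), the weight $\sqrt{1+\kappa\lambda_-}$ is at most $\sqrt{1+\kappa(1+2\cos k_3)/3}$. This function of $k_3$ is non-increasing, and by Jensen's inequality its mean over $[0,\pi]$ is at most $\bar w$. So its integral over $[k_2,\pi]$ is at most $(\pi-k_2)\bar w$, and
$$W_+(s)\le\frac{3\bar w}{\pi^2}\int_{k_1<k_2,\ 2E_1+E_2<3s}\Big(1-\frac{k_2}\pi\Big)\,dk_1\,dk_2 .$$

Substitute $x=2\sin(k_1/2)$ and $y=2\sin(k_2/2)$. The domain becomes
$$D=\{0<x<y,\ 2x^2+y^2<6s\},$$
on which $x\le1$. Bounding convex functions by their chords, we get
$$\frac{1-k_2/\pi}{\cos(k_2/2)}=\frac2\pi\int_0^\infty\frac{dt}{1+ty+t^2}\le1-\Big(\frac12-\frac1\pi\Big)y,\qquad\frac1{\cos(k_1/2)}\le1+\Big(\frac2{\sqrt3}-1\Big)x^2 .$$
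So the new integrand is at most $1-0.1816\,y+0.1548\,x^2$. With $\psi=\arctan\sqrt2$, elliptic polar coordinates give
$$\int_D1=\frac{3\psi}{\sqrt2}\,s,\qquad\int_Dy=2\sqrt2\,s^{3/2},\qquad\int_Dx^2=\frac{9\sqrt2}8\Big(\psi-\frac{\sqrt2}3\Big)s^2 .$$
Since $s^2\le s^{3/2}/\sqrt2$, we obtain
$$W_+(s)\le\frac{3\bar w}{\pi^2}\big(2.0266\,s-0.429\,s^{3/2}\big)\le\bar w\big(0.6161\,s-0.13\,s^{3/2}\big).$$

Now consider $W_-$. By (6.1), $1-\lambda_-<s$ forces every $k_\alpha$ to be less than
$$2\arcsin\frac{\sqrt{3s}}2\le\sqrt{2s}\,\arccos\frac14\le1.319\sqrt{2s},$$
where we used the convexity of $\arcsin$. The weight is at most $\sqrt{1+\kappa}\le\sqrt{3/2}\;\bar w$. Therefore
$$W_-(s)\le\frac12\sqrt{\frac32}\;\bar w\Big(\frac{1.319}\pi\Big)^3(2s)^{3/2}\le0.13\,\bar w\,s^{3/2}.$$
Adding the two bounds proves the lemma. ∎

*Proof of Proposition 5.3.* The trace and determinant of $\Lambda$ are
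$$\lambda+\lambda'=\frac23\sum_\alpha\cos k_\alpha,\qquad\lambda\lambda'=\frac13\sum_{\alpha<\alpha'}\cos k_\alpha\cos k_{\alpha'} .$$
Hence $\mathbb E\lambda\lambda'=0$, $\mathbb E\lambda^2=\frac13$ and $\mathbb E\lambda^2\lambda'^2=\frac1{12}$. Moments of odd total degree vanish, by the shift $k\mapsto k+(\pi,\pi,\pi)$. It follows that
$$\mathbb E\,p(\lambda)=\frac{10}{11}\cdot\frac{43}{48},\qquad\mathbb E\,p(\lambda)\lambda'=0,\qquad\mathbb E\,p(\lambda)\lambda'^2=\frac{10}{11}\cdot\frac{13}{48}.$$
For $|x|\le1$,
$$\sqrt{1+x}=1+\frac x2-\frac{x^2}{2(1+\sqrt{1+x})^2}\le1+\frac x2-\Big(\frac32-\sqrt2\Big)x^2 .$$
Since $p\ge0$, this gives
$$\mathbb E\big[p(\lambda)\sqrt{1+\kappa\lambda'}\,\big]\le0.8144-0.0211\,\kappa^2 .$$

By Lemmas 6.1 and 6.2,
$$\mathbb E\big[\rho(1-\lambda)\sqrt{1+\kappa\lambda'}\,\big]=\int_0^{1/2}W(s)\,|\rho'(s)|\,ds\le0.6161\,\bar w\int_0^{1/2}\rho\le0.5278\,\bar w .$$
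Thus
$$I(\kappa)\le0.8144-0.0211\,\kappa^2+0.5278\sqrt{1+\kappa/3}.$$
The right-hand side is increasing on $[0,1]$, and at $\kappa=1$ it is less than $1.403$. ∎
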